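# Poincaré inequalities, volume doubling and the sharp log-Sobolev bound under Ollivier curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** On manifolds, lower Ricci bounds give Buser's Poincaré inequality, Bishop–Gromov volume doubling and the Bakry–Émery log-Sobolev inequality. We study all three for Ollivier curvature.

- Every bounded-degree graph of non-negative curvature satisfies a scale-invariant Poincaré inequality.
- If the graph is also triangle-free, or has non-negative sectional curvature, it is volume doubling. Gaussian heat kernel bounds, the parabolic Harnack inequality and diffusivity follow.
- Doubling and diffusivity are false for weighted graphs, even for subgraphs of $\mathbb Z^2$ with weights bounded above and below.
- For curvature $K>0$ and sparsity $d$, the worst inverse log-Sobolev constant has order exactly $K^{-3/2}\log(1+d\sqrt K)$. This is the sharp replacement for the Salez–Youssef conjecture, which Münch disproved.

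## 1. Setting and results

Let $V$ be a connected graph with at least two vertices, graph distance $\rho$ and closed balls $B(x,R)$. It carries symmetric edge weights $\omega>0$ and a measure $m$. We put $p(x,y)=\omega(x,y)/m(x)$ and assume, for some $d\ge2$, that
$$\sum_{y\sim x}p(x,y)\le1,\qquad p(x,y)\ge 1/d\quad\text{whenever }x\sim y .$$
Simple random walk on a graph with degrees at most $d$ is the case $\omega=1$, $m=\deg$. Write
$$Lf(x)=\sum_{y\sim x}p(x,y)(f(y)-f(x)),\qquad |\nabla f|(x)=\max_{y\sim x}|f(y)-f(x)|.$$
Let $\hat P=I+\frac12L$ be the lazy kernel and $(X_n)$ the corresponding walk.

The chain has *curvature at least $K$* if $W_1(\hat P(x,\cdot),\hat P(y,\cdot))\le1-K/2$ for all $x\sim y$. This is the Lin–Lu–Yau normalisation of Ollivier curvature. It is equivalent to $\operatorname{Lip}(\hat Pf)\le(1-K/2)\operatorname{Lip}(f)$, and to $\operatorname{Lip}(e^{tL}f)\le e^{-Kt}\operatorname{Lip}(f)$; see [MW]. An edge $xy$ has *non-negative sectional curvature* if $\hat P(x,\cdot)$ and $\hat P(y,\cdot)$ can be coupled at distance at most $1$ almost surely.

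Applying non-negative curvature to each edge of a geodesic gives the comparison principle
$$\operatorname{Lip}(f)\le 1,\quad f(y)-f(x)=\rho(x,y)\quad\Longrightarrow\quad Lf(y)\le Lf(x).\tag{1}$$

### Non-negative curvature

Ollivier [O, Problem L] asked for a discrete Bishop–Gromov theorem. Polynomial growth was proved for transitive graphs by Brena, Hutchcroft and Münch [BHM], who also announced the reversible case. It was proved for bounded-degree graphs by Bai, Cheng and Hua [BCH1]. Ding, Liu and Zhou [DLZ, Theorem 2.1] showed that every non-negatively curved chain in our setting satisfies
$$|B(x,R)|\le(1+R)^{2d}.\tag{2}$$

Sharp heat kernel theory needs more, namely volume doubling and a Poincaré inequality. Both are known for Bakry–Émery curvature [GHH]. For Ollivier curvature both are stated as open in [BCH2]. The diffusive bound $\mathbf E_x\rho(x,X_n)^2\le C_dn$ for simple random walk is conjectured in [BHM] and proved there for transitive graphs. In general, (2) and the Carne–Varopoulos bound give $O(n\log n)$.

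Our first theorem settles the question about the Poincaré inequality.

**Theorem 1.** *Assume non-negative curvature. For all $o\in V$, $R\ge1$, $1\le q<\infty$ and $u:V\to\mathbb R$,*
$$\min_{a\in\mathbb R}\sum_{B(o,R)}|u-a|^q\,m\ \le\ (11\,q\,d^2R)^q\sum_{B(o,4dR)}|\nabla u|^q\,m .$$

No volume hypothesis is needed, as in Rajala's theorem for $CD(K,\infty)$ spaces [R].

**Theorem 2.** *Assume non-negative curvature, integer weights $\omega$, and $m\le d$. Assume also that every edge lying in a triangle has non-negative sectional curvature. Then there is $N=N(d)$ such that, for every $o\in V$,*
$$R\longmapsto R^{-N}\sum_x m(x)\,(R-\rho(o,x))_+^2$$
*is non-increasing on $(0,\infty)$. In particular, $m(B(o,2R))\le3^N m(B(o,R))$ for all $R>0$.*

**Corollary.** *Consider simple random walk on a non-negatively curved graph with degrees at most $d$. Suppose the graph is triangle-free or, more generally, satisfies the triangle hypothesis of Theorem 2. Then $\mathbf E_x\rho(x,X_n)^2\le Cn$. If the graph is infinite, the parabolic Harnack inequality holds, and for $n\ge\max(1,\rho(x,y))$,*
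$$\frac{c\,e^{-C\rho(x,y)^2/n}}{|B(x,\sqrt n)|}\le\hat P^n(x,y)\le\frac{C\,e^{-c\rho(x,y)^2/n}}{|B(x,\sqrt n)|}.$$
*All constants are positive and depend only on $d$.*

I have not been able to remove the triangle hypothesis, so doubling for arbitrary unweighted graphs remains open. The integrality hypothesis cannot be removed, although neither (2) nor Theorem 1 needs it.

**Theorem 3.** *There is an infinite connected subgraph of $\mathbb Z^2$, with weights $\omega\in[\frac15,8]$ and $m(x)=\sum_y\omega(x,y)$, such that:*

- *every edge has non-negative sectional curvature, and hence non-negative Ollivier curvature;*
- *$m$ is not doubling;*
- *$\limsup_n n^{-1}\mathbf E_o\rho(o,X_n)^2=\infty$ for some vertex $o$.*

### Positive curvature

Let $V$ be finite and $\pi=m/m(V)$. Put $\mathcal E(f)=-\pi(fLf)$, and let $\alpha=\inf\mathcal E(f)/\operatorname{Ent}_\pi(f^2)$ be the log-Sobolev constant.

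Salez and Youssef [SY] proved $1/\alpha\le 33K^{-1}\log d$ under Bakry–Émery curvature $K>0$. They conjectured the same order for Ollivier curvature, as a substitute for the Peres–Tetali conjecture refuted in [M1]. Their conjecture holds under non-negative sectional curvature [M1, CMS, SY]. Münch [M2] disproved it in general, using chains with $K^{-1}=d=4n^2$ and $1/\alpha\ge cn^3\log n$.

The upper bound recorded in [M2] gives $1/\alpha\le CK^{-2}\log d$, since the diameter is at most $2/K$. The isoperimetric results of [M1], combined with Gaussian concentration, also lead to a bound of the form $C(d)/K$. We find the optimal dependence on both parameters. Put
$$\Theta=K^{-3/2}\log\big(1+d\sqrt K\big).$$

**Theorem 4.** *There are universal constants $c,C>0$ with the following properties.*

1. *Every finite chain with curvature at least $K>0$ satisfies $1/\alpha\le C\Theta$.*
2. *For all $0<K\le\frac1{64}$ and $d\ge8$, some lazy birth–death chain with curvature at least $K$ and all positive transition probabilities at least $1/d$ satisfies $1/\alpha\ge c\Theta$.*

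We have $\Theta\le d/K$, and $\Theta\asymp d/K$ when $K\le d^{-2}$. So the factor $\log d$ in the conjecture must be replaced by exactly $d$. Theorem 4 also shows that Münch's chains are extremal for their parameters.

## 2. Proof of Theorem 1

Fix $o,R,q$ and let $\delta(x)=(4dR-\rho(o,x))_+$. We show that, for every partition of $V$ into two sets, one side satisfies a Poincaré inequality with zero boundary values.

The first step is an obstacle version of Münch's Laplacian separation principle [M1]. The obstacle $\delta$ is what makes the argument local.

**Lemma 2.1.** *Let $W\subset V$, and let $Z$ be the set of endpoints of edges between $W$ and $W^c$. There is a $1$-Lipschitz function $f$ with $|f|\le\delta$ such that both $(W,f)$ and $(W^c,-f)$ have the following property.*

$(*)$ *If $x\in W$ and $f(x)<\delta(x)$, then $Lf(x)\le0$. If in addition $x\notin Z$, then $x$ has a neighbour $y$ with $f(y)=f(x)-1$.*

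*Proof.* Let $\mathcal F$ be the set of $1$-Lipschitz functions $g$ with $|g|\le\delta$. It is compact, convex and finite-dimensional. For $g\in\mathcal F$ define $Tg=\max(-\delta,\min(\hat Pg,\delta))$ and
$$Sg(x)=\begin{cases}\min\big(\delta(x),\ \inf_{z\in Z}[g(z)+\rho(z,x)]\big),&x\in W,\\[2pt] \max\big(-\delta(x),\ \sup_{z\in Z}[g(z)-\rho(z,x)]\big),&x\notin W.\end{cases}$$

Non-negative curvature gives $Tg\in\mathcal F$. Both expressions defining $Sg$ are $1$-Lipschitz and equal $g$ on $Z$. Every edge lies inside $W$, inside $W^c$ or inside $Z$, so $Sg$ is $1$-Lipschitz. Also $g\le Sg\le\delta$ on $W$ and $-\delta\le Sg\le g$ on $W^c$. Hence $Sg\in\mathcal F$.

Both maps are continuous, so Brouwer's theorem gives $f\in\mathcal F$ with $f=STf$. On $Z$ we have $f=Tf$. Therefore $Lf(z)\le0$ whenever $z\in Z$ and $f(z)<\delta(z)$.

Let $x\in W$ with $f(x)<\delta(x)$. Then $f(x)=f(z)+\rho(z,x)$ for some $z\in Z$, and
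$$f(z)<\delta(x)-\rho(z,x)\le\delta(z).$$
By (1), $Lf(x)\le Lf(z)\le0$. If $x\notin Z$, take $y$ to be the next vertex on a geodesic from $x$ to $z$. The argument for $(W^c,-f)$ is symmetric. ∎

Call $W$ *good* if every $v\ge0$ vanishing outside $W$ satisfies
$$\sum_{B(o,R)}v^q\,m\le(11qd^2R)^q\sum_{B(o,4dR)\cap\{v>0\}}|\nabla v|^q\,m .$$

**Lemma 2.2.** *For every $W\subset V$, either $W$ or $W^c$ is good.*

*Proof.* Take $f$ from Lemma 2.1. By symmetry assume $f(o)\le0$. We show that $W$ is good.

Consider the generator of descent along $f$,
$$\mathcal Ag(x)=\sum_y p(x,y)\,(f(x)-f(y))_+\,(g(y)-g(x)).$$
For finitely supported $g$, the symmetry of $\omega$ gives
$$\sum_V m\,\mathcal Ag=\sum_V m\,g\,Lf.\tag{3}$$

Put $h=3dR-2df-\rho(o,\cdot)$ and $\chi=h_+$. Since $f\ge-4dR$, we have $\chi\le10d^2R$. On $B(o,R)$ we have $f\le R$, so $h>0$ there.

If $h(x)>0$, then $f(x)<\delta(x)$. Indeed, when $\rho(o,x)\ge3dR$ we get $f(x)<0$, and otherwise $f(x)<\frac32R<\delta(x)$. Since $|f|\le\delta$, this also shows $\{h>0\}\subset B(o,4dR)$.

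Let $v\ge0$ vanish outside $W$. Set $g=\chi v^q$ and $U=\{g>0\}$. By $(*)$, $Lf\le0$ on $U$. Outside $U$ we have $\mathcal Ag\ge0$. So (3) yields
$$\sum_U m\,\mathcal Ag\le0.\tag{4}$$

On $U$, convexity of $s\mapsto s^q$ and the inequality $\mathcal A\chi\ge\mathcal Ah$ give
$$\begin{aligned}\mathcal Ag(x)&=v(x)^q\mathcal A\chi(x)+\sum_yp(x,y)(f(x)-f(y))_+\,\chi(y)\,\big(v(y)^q-v(x)^q\big)\\&\ge v(x)^q\mathcal Ah(x)-10qd^2R\,v(x)^{q-1}|\nabla v|(x).\end{aligned}$$

Everywhere, $\mathcal Af\le0$ and $|\mathcal A\rho(o,\cdot)|\le1$. There are two cases.

- On $U\setminus Z$, property $(*)$ gives $\mathcal Af\le-1/d$, so $\mathcal Ah\ge1$.
- On $U\cap Z$ we have $\mathcal Ah\ge-1$. Also $v\le|\nabla v|$, because $v$ vanishes at a neighbour.

In both cases $v^q\mathcal Ah\ge v^q-2v^{q-1}|\nabla v|$. Substituting into (4),
$$\sum_Uv^q\,m\le11qd^2R\sum_Uv^{q-1}|\nabla v|\,m .$$
Hölder's inequality finishes the proof. ∎

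*Proof of Theorem 1.* By changing $u$ outside $B(o,4dR+1)$, we may assume it takes finitely many values. The empty set is good, so there is a least value $a$ of $u$ for which $\{u>a\}$ is good.

The set $\{u<a\}$ is good as well. Either it is empty, or it is the complement of $\{u>a'\}$ for the preceding value $a'$, and Lemma 2.2 applies. Now add the inequalities for $(u-a)_+$ and $(a-u)_+$. ∎

## 3. Proof of Theorem 2

Fix $o$ and put $r=\rho(o,\cdot)$. An *arrow* $x\to y$ is an edge with $r(y)=r(x)+1$. A *star* is a finite non-empty set $D$ such that $x\to y$ and $y\in D$ imply $x\in D$. Every star contains $o$.

For a star $D$ and $x\in D$, define the radial drift inside $D$ and its positivity set:
$$b_D(x)=\sum_{y\in D}p(x,y)(r(y)-r(x))\in[-1,1],\qquad D^+=\{x\in D:b_D(x)>0\}.$$

We will show that if a star has most of its mass near the boundary of a ball, then so does some star inside $D^+$. Integrality forces this process to reach $\{o\}$ after boundedly many steps.

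**Lemma 3.1.** *If $x\to x'$ in a star $D$, then $b_D(x')\le b_D(x)$. Hence every non-empty set $\{x\in D:b_D(x)>s\}$ is a star.*

*Proof.* Let $\phi$ and $\phi'$ both equal $r$ on $D$. Outside $D$, set $\phi=r(x)$ and $\phi'=r(x')$. Then
$$\hat P\phi'(x')-\hat P\phi(x)=1+\tfrac12\big(b_D(x')-b_D(x)\big).\tag{5}$$

For $y\in B(x,1)$ and $y'\in B(x',1)$, put $\Delta=\phi'(y')-\phi(y)$. There are four cases.

- If $y,y'\in D$, then $\Delta\le\rho(y,y')$.
- If $y\in D$ and $y'\notin D$, then $r(y')\ge r(x')$ because $D$ is a star. So $\Delta\le r(y')-r(y)\le\rho(y,y')$.
- If $y\notin D$ and $y'\in D$, no path of arrows leads from $y$ to $y'$. Thus $r(y')-r(y)\le\rho(y,y')-1$. Since $r(y)\le r(x)+1$, again $\Delta\le\rho(y,y')$.
- If $y,y'\notin D$, then $\Delta=1$. This is at most $\rho(y,y')$ unless $y=y'$ forms a triangle with $x$ and $x'$.

If $xx'$ lies in no triangle, integrate $\Delta$ against a $W_1$-optimal coupling of $\hat P(x,\cdot)$ and $\hat P(x',\cdot)$. Otherwise use a coupling with $\rho(y,y')\le1$ almost surely. In both cases (5) is at most $1$. ∎

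**Lemma 3.2.** *There is $k_0=k_0(d)$ such that any sequence of stars $D_0,\dots,D_k$ with $D_{i+1}\subset D_i^+$ has $k\le k_0$.*

*Proof.* Let $F_j=D_{k-j}\cap B(o,j)$, and let $E_j$ be the total weight of arrows ending in $F_j$. Then $E_j\le d|F_j|$.

Let $j<k$ and $x\in F_j$. The weight of arrows from $x$ into $D_{k-j-1}$ strictly exceeds the weight of arrows into $x$. By integrality, the excess is at least $1$. The outgoing arrows end in $F_{j+1}$, so summing over $x$ gives
$$E_{j+1}\ge E_j+|F_j|\ge\max\{1,(1+1/d)E_j\}.$$
For $k\ge1$, (2) now gives $(1+1/d)^{k-1}\le E_k\le d(1+k)^{2d}$. This bounds $k$. ∎

Fix $R>0$ and put $t=R-r$. For $F\subset\{r<R\}$ let $M_i(F)=\sum_Fm\,t^i$. For non-empty $F$ define its mean depth
$$\tau(F)=M_2(F)/M_1(F).$$

**Lemma 3.3.** *Let $D\subset\{r<R\}$ be a star other than $\{o\}$. Suppose $D$ minimises $\tau$ among the stars it contains. Then some star $F\subset D^+$ has $\tau(F)\le4d\,\tau(D)$.*

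*Proof.* Write $\tau=\tau(D)$. Since $b_D(o)>0$, the set $D^+$ is a star. Let $\tau'\ge\tau$ be the least mean depth of a star contained in $D^+$.

For $i=1,2$, summation by parts gives
$$Q_i:=\sum_Dm\,b_D\,t^i=\sum_{x\to y\text{ in }D}\omega(x,y)\big(t(x)^i-t(y)^i\big).$$
Every vertex of $D\setminus\{o\}$ receives an arrow, so $Q_1\ge|D|-1\ge M_0(D)/(2d)$. Along an arrow $t(x)^2-t(y)^2\le2t(x)$, so $Q_2\le2M_1(D)$. By Cauchy–Schwarz,
$$Q_2/Q_1\le4d\,M_1(D)/M_0(D)\le4d\tau.\tag{6}$$

Put $J=M_2-\tau M_1$ and $D(s)=\{x\in D:b_D(x)>s\}$. Then $J(D)=0$. By Lemma 3.1 and minimality, $J(D(s))\ge0$ for all $s$. Since $b_D+1=\int_{-1}^1\mathbf 1_{D(s)}\,ds$ on $D$,
$$Q_2-\tau Q_1=\int_{-1}^1J(D(s))\,ds\ \ge\int_0^1J(D(s))\,ds\ \ge(\tau'-\tau)\int_0^1M_1(D(s))\,ds .$$
The last integral equals $\sum_Dm\,(b_D)_+t$, which is at least $Q_1$. Hence $\tau'\le Q_2/Q_1$, and (6) concludes the proof. ∎

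*Proof of Theorem 2.* Let $D_0$ minimise $\tau$ among stars in $\{r<R\}$. As long as $D_i\ne\{o\}$, let $D_{i+1}$ minimise $\tau$ among stars in $D_i^+$. By Lemma 3.2 we reach $\{o\}$ within $k_0$ steps. By Lemma 3.3,
$$R=\tau(\{o\})\le(4d)^{k_0}\tau(D_0)\le(4d)^{k_0}\tau(\{r<R\}).$$

The function $\Phi(R)=\sum m\,(R-r)_+^2$ is $C^1$, and $\tau(\{r<R\})=2\Phi(R)/\Phi'(R)$. So $R\Phi'(R)\le N\Phi(R)$ with $N=2(4d)^{k_0}$. This is the claimed monotonicity. Finally,
$$R^2m(B(o,2R))\le\Phi(3R)\le3^N\Phi(R)\le3^NR^2m(B(o,R)).\qquad∎$$

*Proof of the Corollary.* Put $\mu=\mathbf E_x\rho(x,X_n)$. By [BHM, §§2.3–2.4], non-negative curvature implies
$$\mu^2\le32n\log\frac{9\,m(B(x,4\mu))}{2\,m(B(x,\mu/8))},\qquad \mathbf P_x\big(|\rho(x,X_n)-\mu|\ge s\sqrt n\big)\le2e^{-s^2/8}.$$
With Theorem 2, these give diffusivity.

Next, $|\nabla u|(x)^2\le d\sum_yp(x,y)(u(y)-u(x))^2$. So Theorem 1 with $q=2$ is the usual Poincaré inequality with an enlarged ball on the right. Under doubling, Jerison's covering argument removes the enlargement; see [Ba, Appendix]. Delmotte's theorem [De] states that, for lazy walks with positive transition probabilities bounded below, doubling together with the Poincaré inequality is equivalent to the parabolic Harnack inequality and to two-sided Gaussian bounds. ∎

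## 4. Proof of Theorem 3

We build a strip whose width grows exponentially, at very slow rates, over very long stretches.

**Profiles.** For $w\ge2$, let $\mathcal P_w$ be the set of positive probability vectors $a$ on $\{0,\dots,w-1\}$ that are strictly log-concave and satisfy $\max a<5\min a$. This set is open in the simplex. It is connected, being convex in the coordinates $\log a$ modulo constants.

Extend each $a$ by zero. Define $\theta_a(j)=a(j)/a(j-1)$ for $0<j<w$, with $\theta_a(0)=\infty$ and $\theta_a(j)=0$ for $j\ge w$. Then $\theta_a$ is strictly decreasing on $\{0,\dots,w\}$.

A *move at $j$* from a profile $a$ to a profile $a'$ changes only the entries $j-1$ and $j$, keeps their sum, and satisfies
$$\theta_{a'}(k+1)\le\theta_a(k),\qquad\theta_a(k+1)\le\theta_{a'}(k)\qquad\text{for all }k\ge0.\tag{7}$$
Leaving a profile unchanged is a move.

*Any two profiles in $\mathcal P_w$ are joined by finitely many moves.* By strict monotonicity, each $a\in\mathcal P_w$ has a neighbourhood in which every pair satisfies (7). Any sufficiently close $a'$ is reached inside that neighbourhood by correcting the partial sums one at a time. So the classes of mutually reachable profiles are open, and connectedness proves the claim.

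*Some move leads from $\mathcal P_w$ to $\mathcal P_{w+1}$.* Take $a\in\mathcal P_w$ close to uniform, and split its last entry into two entries in the proportion $3:1$. The only ratios that change are
$$\theta_{a'}(w-1)=\tfrac34\theta_a(w-1),\qquad\theta_{a'}(w)=\tfrac13.$$
Since $\theta_a(w-1)$ is close to $1$, (7) holds and $a'$ is strictly log-concave. Also $\max a'/\min a'$ is close to $4$, so $a'\in\mathcal P_{w+1}$.

It follows that there are integers $T_w\ge1$ with the following property. Let $(w_i)_{i\ge0}$ be non-decreasing with $w_0=2$, and suppose it takes each value $w\ge2$ at least $T_w$ times. Then there are profiles $a_i\in\mathcal P_{w_i}$ such that $a_i$ arises from $a_{i-1}$ by a move at some $j\equiv i\pmod2$. The parity is arranged by repeating profiles. In particular,
$$a_{i-1}(j-1)+a_{i-1}(j)=a_i(j-1)+a_i(j)\qquad(i\ge1,\ i+j\text{ even}).\tag{8}$$

**The graph.** Choose multiples of four $0=N_0<N_1<\cdots$ with $N_k\ge2N_{k-1}$. Put $\ell_{-1}=0$ and $\ell_0=2$. Let $\log\ell_i$ be linear on each interval $[N_{k-1},N_k]$, increasing by $k$ there. Set $w_i=\lfloor\ell_i\rfloor$.

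The values $\ell_{N_k}$ do not depend on the choice of the $N_k$. So if the $N_k$ grow fast enough, $\log\ell$ is concave and each width $w$ occurs at least $T_w$ times. Take profiles $a_i$ as above.

The vertices are the pairs $(i,j)$ with $i\ge0$, $0\le j\le w_i$ and $i+j$ even. Two vertices are adjacent when both coordinates differ by $1$. This is a connected subgraph of a rotated copy of $\mathbb Z^2$.

Give the edge between columns $i,i+1$ and rows $j,j+1$ the weight $\ell_ia_i(j)$. By (8), vertices in column $i+1$ have row at most $w_i$. So these edges correspond exactly to $0\le j<w_i$, and all weights lie in $[\frac15,8]$.

**Curvature.** By (8), a step of $p$ from $(i,j)$ goes right with probability $\ell_i/(\ell_{i-1}+\ell_i)$. This is non-increasing in $i$. Given the horizontal direction, the odds of going up are $\theta_{a_i}(j)$ for a right step and $\theta_{a_{i-1}}(j)$ for a left step.

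Start two walkers at adjacent vertices. Couple their horizontal steps so that the right walker steps right only if the left one does. Their new columns differ by $1$, and the profiles they use are equal or consecutive.

By (7), we can then couple the vertical steps so that the upper walker steps up only if the lower one does. Their new rows also differ by $1$, so they remain adjacent. Letting both walkers hold together gives the required coupling for $\hat P$.

**Failure of doubling.** Let $o=(0,0)$. Every vertex outside column $0$ has a left neighbour, so $i\le\rho(o,(i,j))\le i+2$. Column $i$ has mass $\ell_{i-1}+\ell_i$. The slope of $\log\ell$ on $[0,N_k]$ is at least $k/N_k$. Hence
$$\frac{m(B(o,2N_k))}{m(B(o,N_k/2))}\ge\frac{(N_k/4)\,\ell_{3N_k/4}}{(N_k+2)\,\ell_{N_k/2}}\ge\frac{e^{k/4}}6\longrightarrow\infty .$$

**Failure of diffusivity.** The column $I_n$ of $X_n$ is a submartingale. Until the time $\sigma$ at which it hits $N_k$, its drift is at least $\frac12\tanh\frac{k}{2N_k}\ge\frac k{8N_k}$. Thus $\mathbf E_o\sigma\le8N_k^2/k$.

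For $n=\lceil16N_k^2/k\rceil$, Markov's inequality gives $\mathbf E_oI_n\ge\mathbf E_oI_{n\wedge\sigma}\ge N_k/2$. Therefore $\mathbf E_o\rho(o,X_n)^2\ge kn/68$. ∎

## 5. Proof of Theorem 4

### The upper bound

For a non-empty set $A$ with $\pi(A)\le\frac12$, let $\lambda(A)$ be the minimum of $\mathcal E(\varphi)/\pi(\varphi^2)$ over non-zero $\varphi$ supported in $A$. Testing with a point mass gives $\lambda(A)\le1$. Lipschitz contraction, applied to eigenfunctions, shows that the spectral gap is at least $K$. Hence $\lambda(A)\ge K/2$.

We will prove that
$$\log\frac1{\pi(A)}\le270\,\Theta\,\lambda(A).\tag{9}$$
The plan is to steer the stationary chain into $A$ and bound the entropy this costs. Adding a drift and paying by a change of measure goes back to [ATW], and was used for Ollivier curvature in [Z, BCH2]. Here the direction of the drift comes from the Dirichlet eigenfunction.

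**Step 1: a Lipschitz envelope.** Put $s=\sqrt{\lambda(A)}\le1$. Let $\varphi\ge0$ be a minimiser, so that $L\varphi=-s^2\varphi$ on $A$. Define
$$h(y)=\max_{x:\,\varphi(x)>0}\big[s^{-1}\log\varphi(x)-\rho(x,y)\big].$$
Then $h$ is $1$-Lipschitz and $e^{sh}\ge\varphi$.

If $x$ attains the maximum for $y$, then $e^{sh(x)}=\varphi(x)$ and $h(x)-h(y)=\rho(x,y)$. Using $e^a\le1+a+a^2$ for $|a|\le1$,
$$-s^2=\frac{L\varphi(x)}{\varphi(x)}\le\frac{Le^{sh}(x)}{e^{sh(x)}}\le sLh(x)+s^2 .$$
By (1), $Lh(y)\ge Lh(x)\ge-2s$, and this holds for every $y$. Moreover, each $y\notin A$ has a neighbour $y^+$ with $h(y^+)=h(y)+1$.

**Step 2: steering.** Put $v=4s$ and
$$\tilde Lg(y)=Lg(y)+v\,\mathbf 1_{y\notin A}\,\big(g(y^+)-g(y)\big),\qquad\nu_t=\pi e^{t\tilde L}.$$
By Step 1, $\tilde Lh\ge v(\frac12-\mathbf 1_A)$. Duhamel's formula and Lipschitz contraction give
$$v\int_0^T\Big(\frac12-\nu_t(A)\Big)dt\le\nu_T(h)-\pi(h)=\int_0^T\nu_t\big((\tilde L-L)e^{(T-t)L}h\big)\,dt\le\frac vK .$$
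Taking $T=4/K$, we find $t_*\le4/K$ with $\nu_{t_*}(A)\ge\frac14$.

**Step 3: the entropy cost.** Let $g_t=\nu_t/\pi>0$ and $H_t=\nu_t(\log g_t)$. Writing $\tilde p$ for the rates of $\tilde L$,
$$H_t'=\sum_{x}\sum_{y\sim x}\nu_t(x)\,\tilde p(x,y)\log\frac{g_t(y)}{g_t(x)}.$$
Apply the elementary inequality
$$\tilde p\log u\le p(u-1)+\big[\tilde p\log(\tilde p/p)-\tilde p+p\big].$$
The first terms sum to $\pi(Lg_t)=0$. The bracket vanishes unless $x\notin A$ and $y=x^+$. In that case it equals $(p+v)\log(1+v/p)-v$, which is at most $v\log(1+dv)$.

Hence $H_t\le tv\log(1+dv)$. On the other hand, Jensen's inequality on $A$ and $A^c$ gives $H_t\ge\nu_t(A)\log(1/\pi(A))-\log2$. At time $t_*$ we obtain
$$\log\frac1{\pi(A)}\le3+\frac{64s}K\log(1+4ds).$$

Divide by $s^2\ge K/2$. The function $s\mapsto s^{-1}\log(1+4ds)$ is decreasing and $s\ge\sqrt K/4$, so the right side becomes at most $6/K+256\,\Theta$. Since $K\le2\le d$, we have $1/K\le2\Theta$. This proves (9).

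**Step 4: capacities.** We use the characterisation of [SS], in the form quoted in [M2, Theorem 2.1]. Up to universal factors, $\alpha$ equals the infimum of
$$\frac{\mathcal E(f)}{\pi(B)\log(1/\pi(B))}$$
over non-empty sets $B$ and functions $f$ with $f|_B=1$ and $\pi(f=0)\ge\frac12$.

Given such $B$ and $f$, put $A=\{f>\frac12\}$. Then
$$\mathcal E(f)\ge\mathcal E\big((f-\tfrac12)_+\big)\ge\tfrac14\lambda(A)\pi(B),\qquad\mathcal E(f)\ge\tfrac K2\pi(f^2)\ge\tfrac K8\pi(A).$$
Using $\log u\le u$ and (9),
$$\pi(B)\log\frac1{\pi(B)}\le\pi(B)\log\frac1{\pi(A)}+\pi(A)\le1100\,\Theta\,\mathcal E(f).$$
Therefore $1/\alpha\le C\Theta$. ∎

### The lower bound

We use a two-parameter version of the slow-then-fast chain of [M2]. Let $n\ge2$ be the largest even integer with $\kappa:=1/(16n^2)\ge K$. Then $n\asymp K^{-1/2}$.

Put $u_k=1/d$ for $k<n$ and $u_k=1/8$ for $k\ge n$. On $\{0,\dots,3n\}$ define
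$$p(k,k+1)=u_k\quad(k<3n),\qquad p(k,k-1)=u_k+\kappa(n+k)\quad(k>0).$$
All these probabilities are at least $1/d$, and the holding probabilities are at least $\frac12$. The drift $p(k,k+1)-p(k,k-1)$ decreases by at least $\kappa$ from each state to the next. The monotone coupling therefore gives curvature at least $\kappa\ge K$.

By detailed balance,
$$\frac{\pi(k)}{\pi(k-1)}\le\Big(1+\frac d{16n}\Big)^{-1}\quad(1\le k\le n),\qquad\Big(1+\frac2n\Big)^{-1}\le\frac{\pi(k)}{\pi(k-1)}\le1\quad(k>n).$$
So $\pi$ is non-increasing, and it varies by a factor of at most $e^4$ on $A=\{n,\dots,3n\}$.

Put $M=n\log(1+d/(16n))$. Monotonicity gives $\pi(A)\le\frac34$ and $\pi(n/2)\le2/n$. The latter implies $\pi(A)\le3n\,\pi(n)\le6e^{-M/2}$. Together these give $\log(1/\pi(A))\ge cM$.

The function $\varphi(k)=(n-|k-2n|)_+$ satisfies $\mathcal E(\varphi)\le\pi(A)$ and $\pi(\varphi^2)\ge cn^2\pi(A)$. It is supported in $A$, so Jensen's inequality gives $\operatorname{Ent}(\varphi^2)\ge\pi(\varphi^2)\log(1/\pi(A))$. Hence
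$$1/\alpha\ge c'n^3\log\Big(1+\frac d{16n}\Big)\ge c''\,\Theta.\qquad∎$$

## References

[ATW] M. Arnaudon, A. Thalmaier, F.-Y. Wang, *Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below*, Bull. Sci. Math. 130 (2006).

[Ba] M. Barlow, *Random Walks and Heat Kernels on Graphs*, Cambridge University Press, 2017.

[BCH1] S. Bai, H. Cheng, B. Hua, *Bounded-degree graphs with nonnegative Ollivier–Ricci curvature have polynomial volume growth*, arXiv:2612.08697.

[BCH2] S. Bai, H. Cheng, B. Hua, *Harmonic functions on graphs with nonnegative Ollivier–Ricci curvature*, arXiv:2612.13096.

[BHM] C. Brena, T. Hutchcroft, F. Münch, *Transitive graphs of non-negative Ollivier–Ricci curvature have polynomial growth*, arXiv:2512.03968v2.

[CMS] P. Caputo, F. Münch, J. Salez, *Entropy and curvature: beyond the Peres–Tetali conjecture*, arXiv:2401.17148.

[De] T. Delmotte, *Parabolic Harnack inequality and estimates of Markov chains on graphs*, Rev. Mat. Iberoam. 15 (1999).

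[DLZ] Y. Ding, S. Liu, C. Zhou, *A short proof of polynomial growth under nonnegative Ollivier–Ricci curvature*, arXiv:2612.15157.

[GHH] Q. Guo, X. Huang, Y. C. Huang, *Nonnegative Bakry–Émery curvature on bounded-degree graphs implies volume doubling and Poincaré inequalities*, arXiv:2607.15522.

[M1] F. Münch, *Ollivier curvature, isoperimetry, concentration, and log-Sobolev inequality*, arXiv:2309.06493.

[M2] F. Münch, *A counterexample to a conjecture by Salez and Youssef*, arXiv preprint, April 2025.

[MW] F. Münch, R. Wojciechowski, *Ollivier Ricci curvature for general graph Laplacians: heat equation, Laplacian comparison, non-explosion and diameter bounds*, Adv. Math. 356 (2019).

[O] Y. Ollivier, *A survey of Ricci curvature for metric spaces and Markov chains*, Adv. Stud. Pure Math. 57 (2010).

[R] T. Rajala, *Local Poincaré inequalities from stable curvature conditions on metric spaces*, Calc. Var. PDE 44 (2012).

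[SS] A. Schlichting, M. Slowik, *Poincaré and logarithmic Sobolev constants for metastable Markov chains via capacitary inequalities*, Ann. Appl. Probab. 29 (2019).

[SY] J. Salez, P. Youssef, *Intrinsic regularity in the discrete log-Sobolev inequality*, arXiv:2503.02793.

[Z] C. Zhou, *Pointwise subexponential growth and near-diffusive displacement on bounded-degree graphs with non-negative Ollivier–Ricci curvature*, arXiv:2607.27162.
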